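\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bR{{\mathbb{R}}}
\def\bE{{\mathbb{E}}}
\def\cD{{\mathscr{D}}}
\def\cH{{\mathscr{H}}}
\def\cL{{\mathscr{L}}}
\def\cP{{\mathscr{P}}}
\def\cQ{{\mathscr{Q}}}
\def\ve{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A characterization of $1$-rectifiable measures in metric spaces]{A characterization of $1$-rectifiable measures in metric spaces, and sharp density criteria in higher dimensions}
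\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Azzam and Mourgoglou showed that a doubling measure with connected support is $1$-rectifiable exactly when its lower $1$-density is positive almost everywhere. We give a characterization that needs neither hypothesis: for every locally finite Borel measure on a separable metric space, the $1$-rectifiable part is the set where an explicit series, built from the masses of clusters of balls, converges. We also determine what becomes of their density criterion in dimension $m\geq 2$. A doubling measure with support $\mathbb{R}^{d}$, $d>m$, is $m$-rectifiable if $\liminf_{r\to0}\mu(B(x,r))/(r^{m}\log^{m-1}(1/r))>0$ almost everywhere. The exponent $m-1$ is optimal, and the order of magnitude of $\mu(B(x,r))$ does not determine whether $\mu$ is $m$-rectifiable. Both facts come from an integral test that is sufficient for $m$-rectifiability in every separable metric space and necessary in snowflakes.
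\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Borel measure $\mu$ on a metric space $X$ is called {\it doubling} when, for some constant $C_\mu$,
\[
0<\mu(B(x,2r))\leq C_{\mu}\,\mu(B(x,r))<\infty\quad\mbox{for all }x\in X,\ r>0.
\]
Such a measure on $\bR^d$, $d\geq2$, vanishes on every smooth curve. Nevertheless, Garnett, Killip, and Schul \cite{GKS} found one that is carried by countably many curves of finite length. Their measure is singular to length, so it is rectifiable only in the broad sense of Federer \cite[3.2.14]{Federer}. This is the sense we use throughout.

\begin{definition}
Let $\mu$ be a Borel measure on a metric space $X$ and $m\geq1$ an integer. An {\it $m$-image} is a set $f(A)$, where $A\subseteq\bR^m$ is bounded and $f:A\to X$ is Lipschitz. A Borel set $E\subseteq X$ is {\it $(\mu,m)$-rectifiable} if countably many $m$-images cover $\mu$-almost all of $E$, and {\it purely $(\mu,m)$-unrectifiable} if it meets every $m$-image in a $\mu$-null set. The measure $\mu$ is {\it $m$-rectifiable} if $X$ is $(\mu,m)$-rectifiable.
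\end{definition}

Azzam and Mourgoglou explained the example of \cite{GKS} in terms of the lower density $\underline{D}^{1}(\mu,x)=\liminf_{r\to0}\mu(B(x,r))/r$.

\begin{theorem}[\cite{AM}]\label{t:AM}
If $\mu$ is doubling and $X=\supp\mu$ is connected, then a compact set $E\subseteq X$ is $(\mu,1)$-rectifiable if and only if $\underline{D}^{1}(\mu,x)>0$ for $\mu$-a.e. $x\in E$.
\end{theorem}

Neither hypothesis can simply be deleted. Length measure on the four-corner Cantor set is doubling on its support and has positive lower density, but is not $1$-rectifiable. Adding a dense set of atoms makes its support connected without changing the last two properties.

A general characterization therefore needs more than the density. Using Jones' $\beta$-numbers, Badger and Schul \cite{BS17} found one for all Radon measures in $\bR^d$. It was extended to pointwise doubling measures in Hilbert space by Naples \cite{Naples}, and to all locally finite measures in Carnot groups by Badger, Li, and Zimmerman \cite{BLZ}. In complete metric spaces, Bate and Valentine \cite{BV} treated the measures $\cH^1|_E$ with $\cH^1(E)<\infty$: these are $1$-rectifiable exactly when, almost everywhere, the lower density is positive and all tangents are connected.

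We characterize $1$-rectifiability for all locally finite measures on all separable metric spaces. Balls are open, and $\cD=\{1,\frac12,\frac14,\dots\}$. For $\lambda>0$, call $B(y,r)$ {\it $\lambda$-heavy} if $\mu(B(y,r))>\lambda r$. A {\it chain} is a finite sequence of balls $B(y_0,r),\dots,B(y_k,r)$ with $|y_i-y_{i+1}|<r$ for each $i$. The {\it cluster} $U_\lambda(x,r)$ is the union of all chains of $\lambda$-heavy balls that start with $B(x,r)$; it is empty if $B(x,r)$ is not $\lambda$-heavy. With the convention $r/0=\infty$, put
\[
J_\lambda(\mu,x)=\sum_{r\in\cD,\ r\leq\lambda}\frac{r}{\mu(U_\lambda(x,r))}.
\]

\begin{theorem}[Main Theorem]
Let $\mu$ be a locally finite Borel measure on a separable metric space $X$, and let
\[
R=\{x\in X: J_\lambda(\mu,x)<\infty\mbox{ for some }\lambda\in\cD\}.
\]
Then $R$ is a Borel set and a countable union of $1$-images, and $X\setminus R$ is purely $(\mu,1)$-unrectifiable. In particular, a Borel set $E$ is $(\mu,1)$-rectifiable if and only if $\mu(E\setminus R)=0$.
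\end{theorem}

The criterion is local. A chain that travels a distance $\ell\geq 10r$ contains at least a fixed multiple of $\ell/r$ disjoint balls. Hence confining the centers of the chains to $B(x,r\log^2(1/r))$ changes the terms of $J_\lambda$ by a summable amount.

The proof also gives the next corollary. Its first case contains Theorem \ref{t:AM}. Its second case extends the connected tangent criterion of \cite{BV} to measures that may be singular to $\cH^1$; the terminology is recalled in Section \ref{s:suff}.

\begin{corollary}\label{c:conn}
Let $\mu$ be a locally finite Borel measure whose support is a separable metric space $X$. Assume one of the following.
\begin{enumerate}
\item $X$ is connected, and for $\mu$-a.e. $x$ there is $c>0$ such that $\mu(B(y,r))\geq c\mu(B(x,r))$ for all small $r$ and all $y\in B(x,3r)$.
\item $X$ is complete, $\mu$ is asymptotically doubling and finite on bounded sets, and at $\mu$-a.e. point every tangent of $\mu$ has connected support.
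\end{enumerate}
Then a Borel set $E$ is $(\mu,1)$-rectifiable if and only if $\underline{D}^{1}(\mu,x)>0$ for $\mu$-a.e. $x\in E$.
\end{corollary}

Much less is known when $m\geq2$. Badger and Schul \cite{BS25} built $m$-rectifiable doubling measures on Ahlfors regular spaces by packing cubes. A theorem of Balka and Keleti \cite{BK} implies that every measure of packing dimension less than $m$ is $m$-rectifiable; see \cite[Corollary 1.2]{Badger}. Very recently, Badger \cite{Badger} constructed $m$-rectifiable doubling measures of packing dimension exactly $m$. We show that in this critical dimension the criterion of Theorem \ref{t:AM} acquires a logarithm.

Say that $X$ has {\it lower dimension greater than $m$} if there are $q>m$ and $c>0$ such that, for $0<r<t\leq1$, every ball of radius $t$ contains at least $c(t/r)^q$ points at mutual distance at least $r$. This holds for $\bR^d$ with $d>m$, and for every Ahlfors $q$-regular space with $q>m$.

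\begin{theorem}\label{t:log}
Let $m\geq1$, and let $\mu$ be a doubling measure whose support $X$ has lower dimension greater than $m$. Then the set
\[
\Big\{x\in X:\liminf_{r\to0}\frac{\mu(B(x,r))}{r^m\log^{m-1}(1/r)}>0\Big\}
\]
is $(\mu,m)$-rectifiable.
\end{theorem}

\begin{theorem}\label{t:example}
Let $2\leq m<d$ and $0\leq p<m-1$. There are doubling measures $\mu$ and $\mu'$ with support $\bR^d$ and the following properties.
\begin{enumerate}
\item We have $\liminf_{r\to0}\mu(B(x,r))/(r^m\log^p(1/r))>0$ for $\mu$-a.e. $x$, and likewise for $\mu'$.
\item There are $C>1$ and a Borel isomorphism $T$, between sets of full measure for $\mu$ and $\mu'$, such that $T_\#\mu=\mu'$ and
\[
C^{-1}\mu(B(x,r))\leq\mu'(B(Tx,r))\leq C\mu(B(x,r))
\]
for all $x$ in the domain of $T$ and all $r>0$.
\item The measure $\mu$ is $m$-rectifiable, while $\mu'$ vanishes on every $m$-image.
\end{enumerate}
\end{theorem}

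Thus the exponent in Theorem \ref{t:log} is optimal, and Theorem \ref{t:AM} is false in every dimension $m\geq2$, even when the support is $\bR^{m+1}$. Moreover, no other condition that depends only on the order of magnitude of $r\mapsto\mu(B(x,r))$ can turn it into a characterization.

Both theorems rest on a test that does not involve doubling. Put
\[
I_m(\mu,x)=\int_0^1\frac{dr}{\mu(B(x,r))^{1/m}}.
\]
Call $X$ a {\it snowflake} if, for some $\alpha>1$, the function $|x-y|^\alpha$ is comparable to a metric. Ultrametric spaces and the von Koch curve are examples.

\begin{theorem}\label{t:dini}
Let $\mu$ be a locally finite Borel measure on a separable metric space $X$, and let $m\geq1$.
\begin{enumerate}
\item The set $\{x:I_m(\mu,x)<\infty\}$ is $(\mu,m)$-rectifiable.
\item If $X$ is a snowflake, then $\{x:I_m(\mu,x)=\infty\}$ is purely $(\mu,m)$-unrectifiable.
\end{enumerate}
\end{theorem}

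This identifies the $m$-rectifiable part of every locally finite measure on a snowflake, for every $m$. It does not do so in $\bR^d$: finding a pointwise characterization there for $2\leq m<d$, as asked in \cite{Badger}, remains open.

Part (1) contains the criterion by packing dimension quoted above. For $m=1$ and $X=\bR^d$, its version for dyadic cubes is in \cite{BS16}. For $m\geq2$, its closest predecessor is \cite[Theorem 2.5]{BS25}, where a similar series is formed from the largest number of children in each generation of a tree of sets. As for part (2), it is reported in \cite{BS25} that Alberti and Cs\"ornyei showed that a particular Cantor set, for which such a series diverges, lies in no Lipschitz image of the plane. Integrals like $I_m$ are familiar from the theory of majorizing measures \cite{Talagrand}.

\section{Proof of the Main Theorem: Necessity}

Distances in every metric space are written $|x-y|$. For a set $K$ and $t>0$, let $K^t=\{y:\dist(y,K)<t\}$. Two points of $K$ lie in the same {\it $t$-component} if they are joined by a finite sequence in $K$ with steps of length less than $t$. We let $n(K,t)$ denote the number of $t$-components. They are relatively open in $K$, and distinct ones are at distance at least $t$. Sums over $r$ run through $\cD$, and $\cL^m$ is Lebesgue measure.

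The function $y\mapsto\mu(B(y,r))$ is lower semicontinuous. So the centers of the $\lambda$-heavy balls of radius $r$ form an open set, on which $U_\lambda(\cdot,r)$ is locally constant. Hence $J_\lambda$ and $R$ are Borel. Note also that $J_{\lambda'}\leq J_\lambda$ when $\lambda'\leq\lambda$.

\begin{remark}\label{r:lift}
Let $\hat X$ be the completion of $X$. A Lipschitz map into $X$ extends to the closure of its domain as a map into $\hat X$. Since subsets of $m$-images are $m$-images, the closure in $X$ of an $m$-image is again one. If $\Gamma$ is a closed $m$-image, then after a dilation there are a compact set $A\subseteq\bR^m$ and a $1$-Lipschitz map $f:A\to\hat X$ with $\Gamma\subseteq f(A)$. Taking the lexicographically least point of each fiber gives a Borel map $g:\Gamma\to A$ with $f(g(x))=x$.
\end{remark}

Both directions of the Main Theorem use the following description of $1$-images. It comes from a classical formula for the length of a minimal spanning tree; compare \cite{INT}. A proof is given in the appendix.

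\begin{lemma}\label{l:tree}
A nonempty metric space $K$ is a $1$-image if and only if
\begin{enumerate}[(i)]
\item there is $C$ such that, for $0<\delta\leq1$, every $\delta$-separated subset of $K$ has at most $C/\delta$ points, and
\item $\sum_{r}r\,n(K,r)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{p:nec}
The set $X\setminus R$ is purely $(\mu,1)$-unrectifiable.
\end{proposition}

\begin{proof}
Since $\mu$ is $\sigma$-finite, it is enough to show that $\mu(F\setminus R)=0$ when $F$ is a Borel subset of a closed $1$-image and $\mu(F)<\infty$. Take $g$ as in Remark \ref{r:lift}, and let $\sigma=g_\#(\mu|_F)$. This is a finite measure on $\bR$, so $\underline{D}^1(\sigma,\cdot)>0$ $\sigma$-a.e. by the differentiation theorem \cite[Theorem 2.12]{Mattila}. Since $g$ does not decrease distances, $\mu(B(x,r))\geq\sigma(B(g(x),r))$ for $x\in F$. Thus almost all of $F$ is covered by the Borel sets
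\[
K_\lambda=\{x\in F: B(x,r)\mbox{ is $\lambda$-heavy for all }r\in\cD,\ r\leq\lambda\},\qquad\lambda\in\cD.
\]
If $r\leq\lambda$ and $S$ is an $r$-component of $K_\lambda$, then $S\subseteq U_\lambda(x,r)$ for every $x\in S$. Therefore $\int_S\mu(U_\lambda(x,r))^{-1}d\mu(x)\leq1$. As $K_\lambda$ is a $1$-image, Lemma \ref{l:tree} gives
\[
\int_{K_\lambda}J_\lambda(\mu,x)\,d\mu(x)\leq\sum_{r\leq\lambda}r\,n(K_\lambda,r)<\infty,
\]
and so $\mu(K_\lambda\setminus R)=0$.
\end{proof}

\section{Proof of the Main Theorem: Sufficiency}\label{s:suff}

Fix $\lambda\in\cD$ and a nonempty set $K\subseteq X$ such that
\begin{equation}\label{e:K}
\mu(K^{4\lambda})<\infty,\qquad B(x,r)\mbox{ is $\lambda$-heavy for all }x\in K,\ r\in\cD,\ r\leq\lambda.
\end{equation}
Call an $8r$-component $S$ of $K$ {\it exposed} if there is a $\lambda$-heavy ball $B(y,r)$ with $2r\leq\dist(y,S)<3r$, and {\it enclosed} otherwise. Let $e(r)$ be the number of enclosed $8r$-components $S\neq K$ with $\dist(S,K\setminus S)<16r$.

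\begin{lemma}\label{l:reduction}
If \eqref{e:K} holds and $\sum_{r\leq\lambda}r\,e(r)<\infty$, then $K$ is a $1$-image.
\end{lemma}

The idea of paying for the gaps of $K$ with mass lying off $K$ is taken from \cite{AM}. Pairs of nearby components play a related role in \cite{BV}.

\begin{proof}
We check the two conditions of Lemma \ref{l:tree}. For $r\leq\lambda$, the balls of radius $r$ about the points of a $2r$-separated subset of $K$ are disjoint and $\lambda$-heavy. So there are at most $\mu(K^{4\lambda})/(\lambda r)$ of them. This gives (i), and shows that each $n(K,t)$ is finite.

Let $a(r)$ be the number of exposed $8r$-components. The heavy ball attached to such a component $S$ lies in $\{z:r<\dist(z,S)<4r\}$. These sets are disjoint for different $S$, and on each of them $\dist(z,S)=\dist(z,K)$. Hence
\[
\lambda r\,a(r)\leq\mu(\{z:r<\dist(z,K)<4r\}).
\]
A point lies in at most two of the sets on the right, so
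\[
\sum_{r\leq\lambda}r\,a(r)\leq2\lambda^{-1}\mu(K^{4\lambda}).
\]
An $8r$-component at distance at least $16r$ from the rest of $K$ is also a $16r$-component. Therefore $n(K,8r)\leq n(K,16r)+a(r)+e(r)$. Multiplying by $r$ and summing, we find that $\Sigma_\delta=\sum_{\delta\leq r\leq\lambda}r\,n(K,8r)$ satisfies
\[
\Sigma_\delta\leq\tfrac12\Sigma_\delta+\lambda\,n(K,16\lambda)+\sum_{r\leq\lambda}r\,(a(r)+e(r)).
\]
So $\Sigma_\delta$ is bounded independently of $\delta>0$, which gives (ii).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{p:nec}, it remains to cover $R$ by $1$-images. Since $X$ is separable, $\mu$ is locally finite, and $J_\lambda$ is monotone in $\lambda$, the set $R$ is a countable union of sets $K$ for each of which there are $\lambda\in\cD$ and $M<\infty$ with $\mu(K^{4\lambda})<\infty$ and $J_\lambda\leq M$ on $K$. Such a set satisfies \eqref{e:K}.

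Let $r\leq\lambda$, let $S$ be an enclosed $8r$-component, and let $x\in S$. Along a chain of $\lambda$-heavy balls starting with $B(x,r)$, the distance from the center to $S$ changes by less than $r$ at each step and never lies in $[2r,3r)$. It therefore stays below $2r$, and
\begin{equation}\label{e:trap}
U_\lambda(x,r)\subseteq S^{3r}\quad\mbox{for all }x\in S.
\end{equation}
For $\delta>0$ define
\[
\Phi(z)=\sum_{\delta\leq r\leq\lambda}\ \sum_{S}\frac{r}{\mu(S^{3r})}\mathbf{1}_{S^{3r}}(z),
\]
where $S$ runs through the enclosed $8r$-components. Given $z$, pick $x\in K$ with $|x-z|<\dist(z,K)+\delta$. If $r\geq\delta$ and $z\in S^{3r}$, then $|x-z|<4r$, so $\dist(x,S)<7r$ and $x\in S$. Thus at most one $S$ contributes for each $r$, and \eqref{e:trap} gives $\Phi(z)\leq J_\lambda(\mu,x)\leq M$. Integrating,
\[
\sum_{\delta\leq r\leq\lambda}r\,e(r)\leq\int\Phi\,d\mu\leq M\mu(K^{4\lambda}).
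\]
Let $\delta\to0$ and apply Lemma \ref{l:reduction}.
\end{proof}

We now recall the terms used in Corollary \ref{c:conn}. The measure $\mu$ is {\it asymptotically doubling} if $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ for $\mu$-a.e. $x$. Given $r_i\to0$, let $\mu_i$ be $\mu$ divided by the mass of the closed ball with center $x$ and radius $r_i$. Suppose that the spaces $(X,|\cdot|/r_i)$ embed isometrically in a complete separable space $Z$, with $x$ always sent to the same point $z$. If $\mu_i$ then converges to a measure $\tau$ when tested against bounded continuous functions with bounded support, we call $\tau$ a {\it tangent} of $\mu$ at $x$. Under the hypotheses of case (2), at $\mu$-a.e. $x$ every sequence $r_i\to0$ has a subsequence along which a tangent exists; see \cite[Propositions 2.20 and 5.3]{Bate} or \cite[Section 2]{BV}.

\begin{proof}[Proof of Corollary \ref{c:conn}]
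The lower density is positive on $R$, so the condition is necessary. For sufficiency, we cover almost all of $\{\underline D^1(\mu,\cdot)>0\}$ by countably many sets $K$ that satisfy \eqref{e:K} and have $e(r)=0$ for all $r\leq\lambda$.

In case (1), we can choose the sets $K$ so that $B(y,r)$ is $\lambda$-heavy whenever $r\leq\lambda$ and $y\in K^{3r}$. If $S\neq K$ is an $8r$-component, then $\dist(\cdot,S)$ takes the value $2r$, because $X$ is connected. So $S$ is exposed.

In case (2), let $F_k$ be the set of $x$ such that $\mu(B(x,2r))\leq k\mu(B(x,r))$ and $\mu(B(x,r))\geq r/k$ for all $r<1/k$. We claim that for a.e. $x\in F_k$ there is $\lambda\in\cD$ with the following property: if $r\leq\lambda$ and $y\in F_k\cap B(x,16r)$, then a chain of $\lambda$-heavy balls joins $B(x,r)$ to $B(y,r)$. Granting this, split $F_k$ into sets $K$ with a common $\lambda$ and $\mu(K^{4\lambda})<\infty$. An $8r$-component $S$ with $\dist(S,K\setminus S)<16r$ is then joined to $K\setminus S$ by a chain of $\lambda$-heavy balls, and one of these balls exposes $S$.

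Suppose the claim fails at a typical $x$, with parameters $r_i\leq\lambda_i\to0$ and points $y_i$. Pass to a subsequence with $\mu_i\to\tau$, and measure distances in $Z$. By the doubling inequality at $x$ and $y_i$, the balls of radius $1/8$ about $z$ and $y_i$ have $\mu_i$-mass at least $k^{-8}$ for large $i$. Choose a finite set $P\subseteq\supp\tau$ such that the closed set $\{w:|w-z|\leq17\}\setminus P^{1/8}$ has $\tau$-mass less than $k^{-8}$. The same bound holds for $\mu_i$ when $i$ is large, so $z,y_i\in P^{1/4}$.

Since $\supp\tau$ is connected, we may enlarge $P$ to a finite subset of $\supp\tau$ with a single $\frac14$-component. There is $c\in(0,k^{-8})$ with $\mu_i(B(w,1/8))\geq c$ for all $w\in P$ and all large $i$. Replace each $w\in P$ by a point of $X$ in $B(w,1/8)$. Back in $X$, this produces a chain from $B(x,r_i)$ to $B(y_i,r_i)$ whose balls have mass at least $c\mu(B(x,r_i))\geq cr_i/k$. These balls are $\lambda_i$-heavy for large $i$, a contradiction.
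\end{proof}

\section{Proof of Theorem \ref{t:dini}: Sufficiency}

If $I_1(\mu,x)<\infty$, then $\sum_r r/\mu(B(x,r))<\infty$. In particular all small balls about $x$ are $1$-heavy, and so $x\in R$. This settles the case $m=1$, and we assume $m\geq2$ in this section.

In the next two lemmas, $\nu$ is a Borel probability measure whose support is a compact metric space $K$ with $\diam K\leq1$. For a finite Borel partition $\cP$ of $K$, write
\[
\|\cP\|=\sum_{Q\in\cP}\nu(Q)^{1-1/m}.
\]
This is comparable to the total perimeter of a family of cubes in $\bR^m$ with volumes $\nu(Q)$. The first lemma is a substitute for dyadic cubes, which are not available without a doubling assumption.

\begin{lemma}\label{l:merge}
If the sets of $\cP$ have diameter at most $s$, then there is a coarser partition $\cP'$, into sets of diameter at most $8s$, with
\[
\|\cP'\|\leq\frac1{16}\|\cP\|+2^{10}\int\nu(B(x,s))^{-1/m}\,d\nu(x).
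\]
\end{lemma}

\begin{proof}
Let $\Lambda=32^m$ and $\gamma=1-1/m$, so that $\gamma\geq1/m$. Call $Q\in\cP$ {\it good} if $\nu(B(x,s))\leq\Lambda^2\nu(Q)$ for all $x\in Q$. In this case
\[
\nu(Q)^\gamma\leq2^{10}\int_Q\nu(B(x,s))^{-1/m}\,d\nu(x).
\]
We keep the good sets in $\cP'$.

In each remaining set $Q$, pick $x_Q$ with $\nu(B(x_Q,s))>\Lambda^2\nu(Q)$. Go through these points in order of decreasing $\nu(B(x_Q,s))$, and select a point if it is at distance at least $3s$ from all those selected before. Call the selected points $x_i$, and let $B_i=B(x_i,s)$. Each remaining $Q$ can be assigned to an index $i$ with
\[
|x_Q-x_i|<3s\qquad\mbox{and}\qquad\nu(B_i)>\Lambda^2\nu(Q).
\]
Let $G_i$ be the union of the sets assigned to $i$. Then $\diam G_i\leq8s$, and the sets $G_i$ complete $\cP'$.

No set of $\cP$ meets two of the balls $B_i$. As $t\mapsto t^\gamma$ is subadditive, it follows that $\sum_i\nu(B_i)^\gamma\leq\|\cP\|$. If $\nu(G_i)\leq\nu(B_i)/\Lambda$, then $\nu(G_i)^\gamma\leq\frac1{32}\nu(B_i)^\gamma$. Otherwise every $Q$ assigned to $i$ has $\nu(Q)<\nu(G_i)/\Lambda$, and
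\[
\nu(G_i)^\gamma=\sum_{Q\subseteq G_i}\nu(Q)\,\nu(G_i)^{-1/m}\leq\frac1{32}\sum_{Q\subseteq G_i}\nu(Q)^\gamma.
\]
Together, the two cases give $\sum_i\nu(G_i)^\gamma\leq\frac1{16}\|\cP\|$.
\end{proof}

\begin{lemma}\label{l:param}
Let $r_j=8^{-j}$. Let $\cP_0,\dots,\cP_n$ be finite Borel partitions of $K$, each refining the previous one, such that the sets of $\cP_j$ have diameter at most $r_j$. For every $L>0$ there are $A\subseteq[0,1]^m$ and an $8L$-Lipschitz map $f:A\to K$ with
\[
\nu(\{x:\dist(x,f(A))\leq r_n\})\geq1-\frac{C_m}{L}\sum_{j=0}^nr_j\|\cP_j\|.
\]
\end{lemma}

\begin{proof}
Assign to each $Q\in\cP_j$ a half-open interval $I_Q$ of length $\nu(Q)$, so that the intervals of each generation partition $[0,1)$ and are nested in the same way as the sets. Let $h:[0,1)^m\to[0,1)$ interleave the binary digits of the coordinates. The preimage under $h$ of a $2^m$-adic interval is a dyadic cube whose volume is the length of that interval.

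Apart from an endpoint, $I_Q$ is the disjoint union of the maximal $2^m$-adic intervals it contains, and at most $2^{m+1}$ of these have any given length. Their preimages are disjoint dyadic cubes of total volume $\nu(Q)$, with at most $2^{m+1}$ cubes of each side $\ell$, and with $\ell\leq\nu(Q)^{1/m}$. For $Q\in\cP_j$, delete from each of these cubes the points within $r_j/L$ of its boundary, and let $A_{j,Q}$ be the union of what is left. Since $m\geq2$, the deleted volume is at most
\[
2^{m+1}\sum_{\ell\in\cD,\ \ell\leq\nu(Q)^{1/m}}2m\,\ell^{m-1}\frac{r_j}{L}\leq\frac{C_m}{L}\,r_j\,\nu(Q)^{1-1/m}.
\]
So $A=\bigcap_{j=0}^n\bigcup_{Q\in\cP_j}A_{j,Q}$ has $\cL^m(A)\geq1-C_mL^{-1}\sum_jr_j\|\cP_j\|$.

For $a\in A$, let $Q_j(a)\in\cP_j$ be the set with $h(a)\in I_{Q_j(a)}$. These sets decrease with $j$. Fix a point in each set of $\cP_n$, and let $f(a)$ be the point fixed in $Q_n(a)$. Suppose $f(a)\neq f(b)$, and let $j$ be the first index with $Q_j(a)\neq Q_j(b)$. Then $|a-b|\geq r_j/L$ and $|f(a)-f(b)|\leq8r_j$, so $f$ is $8L$-Lipschitz. Finally, the sets of $\cP_n$ that meet $f(A)$ have total mass at least $\cL^m(A)$, because $\cL^m(A_{n,Q})\leq\nu(Q)$.
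\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dini}(1)]
It is enough to treat a nonempty Borel set $E$ with $I_m(\mu,\cdot)\leq M$ on $E$ and $\mu(E^t)<\infty$ for some $t\in(0,1]$. There are three steps.

\begin{enumerate}[(a)]
\item {\it Reduction to a compact space.} For $x\in E$ and $r\leq1$, monotonicity of the integrand gives $\mu(B(x,r))\geq(r/M)^m$. So $E$ is totally bounded, and its closure $K$ in $\hat X$ is compact. Fix a dense sequence in $E$. For $y\in E^t\setminus K$, let $\pi(y)$ be the first term of the sequence at distance less than $2\dist(y,K)$ from $y$. Let $\pi(y)=y$ for $y\in E^t\cap K$. Then $\nu=\pi_\#(\mu|_{E^t})$ is a finite measure on $K$ with $\nu\geq\mu|_E$.

Let $x\in K$, and take $x_i\in E$ with $x_i\to x$. For $r<t$ and large $i$ we have $\pi(B(x_i,r))\subseteq B(x,4r)$. By Fatou's lemma, $\int_0^t\nu(B(x,4r))^{-1/m}dr\leq M$. After scaling the metric and the measure and changing $M$, we may thus assume that
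\[
\diam K\leq1,\qquad\nu(K)=1,\qquad I_m(\nu,x)\leq M\mbox{ for all }x\in K.
\]
It suffices to show that $\nu$ is $m$-rectifiable.

\item {\it Construction of partitions.} Fix $n$. Since $\nu(B(x,r))\geq(r/M)^m$, a maximal $r_n/2$-separated set has at most $(4M/r_n)^m$ points. It yields a partition $\cP_n$ into at most that many sets of diameter at most $r_n$. By H\"older's inequality, $r_n\|\cP_n\|\leq4M$. Apply Lemma \ref{l:merge} repeatedly to obtain $\cP_{n-1},\dots,\cP_0$, with
\[
r_{j-1}\|\cP_{j-1}\|\leq\frac12r_j\|\cP_j\|+2^{13}\int r_j\,\nu(B(x,r_j))^{-1/m}\,d\nu(x).
\]
For every $x$ we have $\sum_{j\geq1}r_j\nu(B(x,r_j))^{-1/m}\leq2M$. Summing over $j$ gives $\sum_{j=0}^nr_j\|\cP_j\|\leq CM$ with an absolute constant $C$.

\item {\it Passage to the limit.} Fix $L>CC_mM$, and let $f_n:A_n\to K$ be given by Lemma \ref{l:param}. Along a subsequence, the closures of the graphs of $f_n$ converge in the Hausdorff metric of $[0,1]^m\times K$. The limit is the graph of an $8L$-Lipschitz map, whose image $\Gamma$ is compact. For each $\ve>0$, the set $\Gamma^\ve$ contains $\{x:\dist(x,f_n(A_n))\leq r_n\}$ for some $n$. Hence $\nu(\Gamma)\geq1-CC_mM/L$. Letting $L\to\infty$ completes the proof.\qedhere
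\end{enumerate}
\end{proof}

\section{Proof of Theorem \ref{t:dini}: Necessity}

A measure on an $m$-image may come from a singular measure on $\bR^m$. The first lemma lets us work with Lebesgue measure instead.

\begin{lemma}\label{l:brenier}
Let $F$ be a Borel subset of a closed $m$-image, with $0<\mu(F)<\infty$. There are a compact set $A\subseteq\bR^m$ with $\cL^m(A)>0$, a $1$-Lipschitz map $\varphi:A\to\hat X$, and a constant $C$ such that $\varphi_\#(\cL^m|_A)\leq C\mu|_F$.
\end{lemma}

\begin{proof}
Take $f$ and $g$ as in Remark \ref{r:lift}. Then $\sigma=g_\#(\mu|_F)/\mu(F)$ is a probability measure carried by the compact domain of $f$. By Brenier's theorem \cite{Brenier}, there is a convex function $u$ on $(0,1)^m$ whose gradient pushes Lebesgue measure on this cube forward to $\sigma$. The gradient of a convex function has locally bounded variation, so it is Lipschitz on some set of positive measure \cite[Sections 6.3 and 6.6]{EG}. Choose a compact subset $A$ of this set that has positive measure and is mapped by $\nabla u$ into the domain of $f$. Then $\varphi=f\circ\nabla u$ is Lipschitz on $A$, and
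\[
\varphi_\#(\cL^m|_A)\leq f_\#\sigma=\mu|_F/\mu(F).
\]
A dilation of $A$ makes $\varphi$ $1$-Lipschitz.
\end{proof}

The conclusion of the theorem is unchanged by a bi-Lipschitz change of metric. We may therefore assume that $|x-y|^\alpha$ satisfies the triangle inequality on $X$, and hence on $\hat X$, for some $\alpha>1$.

\begin{lemma}\label{l:line}
Let $A\subseteq\bR$ be compact and $\varphi:A\to\hat X$ be $1$-Lipschitz. For each $r\in\cD$, the set $A$ can be partitioned into $N(r)$ Borel pieces so that $|\varphi(a)-\varphi(b)|<r$ whenever $a$ and $b$ lie in the same piece, and
\[
\sum_r rN(r)\leq2+C_\alpha\diam A.
\]
\end{lemma}

\begin{proof}
Let $I$ range over the gaps of $A$, that is, the bounded components of $\bR\setminus A$, and let $|I|$ denote length. Given $a<b$ in $A$ and $\ve>0$, we can go from $a$ to $b$ along an increasing sequence in $A$, each step of which either crosses a single gap or is shorter than $\ve$. The $\alpha$-th powers of the short steps add up to at most $\ve^{\alpha-1}(b-a)$. Letting $\ve\to0$ gives
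\begin{equation}\label{e:gaps}
|\varphi(a)-\varphi(b)|^\alpha\leq\sum_{I\subseteq(a,b)}|I|^\alpha.
\end{equation}
Put $v(a)=\sum_{I\subseteq(-\infty,a)}\min\{|I|/r,1\}^\alpha$, and take as pieces the level sets of the integer part of $v$. If $a<b$ lie in the same piece, then $v(b)-v(a)<1$. So every gap between them is shorter than $r$, and \eqref{e:gaps} gives $|\varphi(a)-\varphi(b)|<r$. Moreover,
\[
N(r)\leq1+\sum_I\min\{|I|/r,1\}^\alpha.
\]
Since $\alpha>1$, we have $\sum_r r\min\{|I|/r,1\}^\alpha\leq C_\alpha|I|$, and the estimate follows.
\end{proof}

The rest of the proof is a slicing argument in the spirit of the Loomis--Whitney inequality \cite{LW}.

\begin{proof}[Proof of Theorem \ref{t:dini}(2)]
Suppose that some closed $m$-image contains a Borel set $F$ with $0<\mu(F)<\infty$ on which $I_m(\mu,\cdot)=\infty$. Take $A$ and $\varphi$ from Lemma \ref{l:brenier}. Identify $\bR^k$ with the span of the first $k$ coordinate vectors. For $1\leq k\leq m$ and $a\in A$, let
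\[
V_k(a,r)=\cL^k(\{b\in A\cap(a+\bR^k):|\varphi(a)-\varphi(b)|<kr\}),
\]
and put
\[
W_k(a)=\sum_r r\,V_k(a,r)^{-1/k},\qquad W_0=0.
\]
We show by induction that each $W_k$ is integrable on $A$.

Fix a line $\ell$ parallel to the $k$-th axis. Let $P$ be one of the $N(r)$ pieces of $A\cap\ell$ from Lemma \ref{l:line}, and suppose it has length $|P|>0$. Integrals over $P$ and $A\cap\ell$ are taken with respect to length, and we suppress the argument $r$. If $k=1$, then $V_1\geq|P|$ on $P$, so $\int_PV_1^{-1}\leq1$. If $k\geq2$, then Fubini's theorem and the triangle inequality give $V_k(a)\geq\int_PV_{k-1}$ for all $a\in P$. By H\"older's inequality,
\begin{align*}
\int_PV_k^{-1/k}&\leq|P|\Big(\int_PV_{k-1}\Big)^{-1/k}
\leq\Big(\int_PV_{k-1}^{-1/(k-1)}\Big)^{(k-1)/k}\\
&\leq1+\int_PV_{k-1}^{-1/(k-1)}.
\end{align*}
In both cases, we sum over $P$, multiply by $r$, and sum over $r$ to get
\[
\int_{A\cap\ell}W_k\leq2+C_\alpha\diam A+\int_{A\cap\ell}W_{k-1}.
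\]
Integrating over the lines $\ell$ that meet $A$ completes the induction.

So $W_m(a)<\infty$ for a.e. $a\in A$. By Lemma \ref{l:brenier}, $\varphi(a)\in F$ for a.e. $a\in A$, and $V_m(a,r)\leq C\mu(B(\varphi(a),mr))$. Hence $I_m(\mu,\varphi(a))<\infty$ for some $a$ with $\varphi(a)\in F$. This contradicts the choice of $F$.
\end{proof}

\section{Proof of Theorems \ref{t:log} and \ref{t:example}}

The point of the next proof is that, for a doubling measure, a lower bound on the masses of balls improves itself.

\begin{proof}[Proof of Theorem \ref{t:log}]
We use the cubes of \cite[Theorem 2.1]{KRS}. For each $\rho\leq1/7$, there are nested Borel partitions $\cQ_j$ of $X$ such that every $Q\in\cQ_j$ has a point $\zeta_Q$ with
\[
B(\zeta_Q,\rho^j/4)\subseteq Q\subseteq B(\zeta_Q,2\rho^j).
\]
For $j\geq0$, the inner ball contains at least $c(16\rho)^{-q}$ points at mutual distance at least $4\rho^{j+1}$, provided $\rho<1/16$. These points lie in different children of $Q$. Since $q>m$, we can fix $\rho$ so that every such cube has at least $4\rho^{-m}$ children.

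Let $Q_j(x)$ be the cube of $\cQ_j$ that contains $x$. By doubling, $\mu(Q_j(x))$ is comparable to $\mu(B(x,\rho^j))$, and there is $\delta>0$ such that each child carries at least the fraction $\delta$ of the mass of its parent. Choose $\beta\in(1/2,1)$ with $\delta^{1-\beta}\geq1/2$.

Fix a cube of $\cQ_0$, and let $\bE$ denote the $\mu$-average over it. On this cube, define
\[
Y_j(x)=\frac{\rho^{jm}(j+1)^{m-1}}{\mu(Q_j(x))}.
\]
Then $Y_{j+1}\leq C_0Y_j$ with $C_0=2^m/\delta$. Summing over the children $Q'$ of $Q=Q_j(x)$,
\[
\bE[Y_{j+1}^\beta\mid\cQ_j]\geq\rho^{m\beta}\,Y_j^\beta\sum_{Q'}\Big(\frac{\mu(Q')}{\mu(Q)}\Big)^{1-\beta}\geq4\delta^{1-\beta}Y_j^\beta\geq2Y_j^\beta.
\]
For $H>Y_0$, let $\tau$ be the first index with $Y_j>H$. The last inequality gives
\[
\bE\big[\mathbf 1_{\{\tau>j\}}Y_j^\beta\big]\leq\bE\,Y_{\min\{j+1,\tau\}}^\beta-\bE\,Y_{\min\{j,\tau\}}^\beta.
\]
The right side telescopes, so $\sum_j\bE[\mathbf 1_{\{\tau>j\}}Y_j^\beta]\leq(C_0H)^\beta$. As $H$ is arbitrary, $\sum_jY_j^\beta<\infty$ at almost every point where $\sup_jY_j<\infty$. These are exactly the points of the set in the theorem.

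At such a point, $I_m(\mu,x)$ is finite provided that
\[
\sum_j\rho^j\mu(Q_j(x))^{-1/m}=\sum_jY_j^{1/m}(j+1)^{-(m-1)/m}
\]
is finite. For $m=1$ this holds because $\beta<1$. For $m\geq2$ we have $m\beta>1$, and H\"older's inequality bounds the sum by
\[
\Big(\sum_jY_j^\beta\Big)^{\frac1{m\beta}}\Big(\sum_j(j+1)^{-\frac{(m-1)\beta}{m\beta-1}}\Big)^{1-\frac1{m\beta}}.
\]
The second series converges, again because $\beta<1$. Theorem \ref{t:dini}(1) now applies.
\end{proof}

\begin{remark}
For $m\geq2$, the assumption on the lower dimension cannot be replaced by connectedness. Give $[0,1]$ the metric $\omega(|x-y|)$, where $\omega(t)=t^{1/m}/\log(A/t)$. If $1<\alpha<m$ and $A$ is large, then $\omega$ and $\omega^\alpha$ are increasing and concave on $(0,1]$, so this space is a connected snowflake. Lebesgue measure is doubling on it, and small balls of radius $r$ have mass comparable to $r^m\log^m(1/r)$. By Theorem \ref{t:dini}(2), this measure vanishes on every $m$-image. On the other hand, a lower bound by $r^m\log^p(1/r)$ with $p>m$ implies $m$-rectifiability in every separable metric space, by Theorem \ref{t:dini}(1).
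\end{remark}

In the next proof we make measures doubling by giving equal weight to all children that touch the boundary of their parent. This is a standard device; compare \cite{GKS,KRS}.

\begin{proof}[Proof of Theorem \ref{t:example}]
Let $n=d-m+1\geq2$. Choose $s\in(p+1,m)$ and then $\beta\in(0,1)$ with $\beta(s-p)>1$. Put $\eta=1-s/m$ and $g_j=(j+1)^s$. Choose an integer $b\geq3$ so large, and then $\delta>0$ so small, that
\begin{gather*}
b\leq(b-2)^n,\qquad b^m\leq(b-2)^d,\qquad b^\beta\geq2^{s+2},\\
b^n\delta^{1-\beta}\leq1,\qquad b^n\delta\leq b^{-2/\eta}.
\end{gather*}
We use half-open $b$-adic cubes. Those of generation $j\geq0$ have side $b^{-j}$, and $Q_j(x)$ is the one containing $x$. Two cubes {\it touch} if their closures meet. A child is a {\it boundary child} if its closure meets the boundary of its parent.

\begin{enumerate}[(a)]
\item {\it A measure $\nu$ on $\bR^n$.} Give each unit cube mass $1$. Suppose a cube $Q$ of generation $j$ has received its mass, and put $\theta(Q)=b^j\nu(Q)$. Select one child of $Q$ if $\theta(Q)<g_j$, and $b$ children otherwise, never selecting a boundary child. Each unselected child gets the fraction $\delta$ of $\nu(Q)$, and the selected children share the rest equally. Every child then gets at least the fraction $\delta$. The boundary children together get at most the fraction $b^n\delta<1$. So these rules define a Borel measure that vanishes on the boundaries of all cubes.

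When $b$ children are selected, no child has a larger $\theta$ than its parent. When one is selected, every child has $\theta<bg_j$. By induction,
\begin{equation}\label{e:upper}
\theta(Q_j(x))\leq bg_j\quad\mbox{for all $x$ and $j$}.
\end{equation}

\item {\it A lower bound for $\theta$.} Work on one unit cube, with $\nu$ as the probability measure, and let $Z_j=(g_j/\theta(Q_j(x)))^\beta$. Suppose $Q=Q_j(x)$ has one selected child. Summing over its children $Q'$, we see that the average of $Z_{j+1}$ over $Q$ is at most
\[
2^sb^{-\beta}Z_j\sum_{Q'}\Big(\frac{\nu(Q')}{\nu(Q)}\Big)^{1-\beta}\leq2^sb^{-\beta}(1+b^n\delta^{1-\beta})Z_j\leq\frac12Z_j.
\]
Otherwise $Z_j\leq1$, and $Z_{j+1}\leq2^s/\delta$ on $Q$. Hence $\bE Z_{j+1}\leq\frac12\bE Z_j+2^s/\delta$, and $\bE Z_j$ is bounded. By Chebyshev's inequality, the probability that $\theta(Q_j(x))<(j+1)^p$ is $O((j+1)^{-\beta(s-p)})$, which is summable. So for $\nu$-a.e. $x$,
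\begin{equation}\label{e:lower}
\theta(Q_j(x))\geq(j+1)^p\quad\mbox{for all large }j.
\end{equation}

\item {\it The measures $\mu$ and $\mu'$.} Let $\mu=\cL^{m-1}\times\nu$ on $\bR^d$. Call a child of a cube in $\bR^d$ selected if its projection to $\bR^n$ is selected. Each cube has at most $b^m\leq(b-2)^d$ selected children, and every other child gets the fraction $\delta'=b^{1-m}\delta$ of its mass.

Starting from the identity on the unit cubes and working downwards, we can therefore build a bijection $T$ of the family of cubes that preserves generations and inclusions, and that never sends a selected child to a boundary child. Define $\mu'(T(Q))=\mu(Q)$. Under $\mu'$, each boundary child gets exactly the fraction $\delta'$ of the mass of its parent, and each child gets at least this fraction. Since $b^d\delta'=b^n\delta<1$, this again defines a Borel measure that vanishes on the boundaries of all cubes. Thus $T$ induces a Borel isomorphism between sets of full measure, with $T_\#\mu=\mu'$.

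\item {\it Doubling.} Consider two distinct touching cubes of the same generation, and the first generation in which their ancestors differ. In that generation, the $\mu'$-masses of the two ancestors have ratio at most $1/\delta'$. In every later generation both ancestors are boundary children, so the ratio does not change. Thus touching cubes of the same generation have comparable $\mu'$-mass. The same argument applies to $\nu$, and the conclusion passes to $\mu$.

For each of the three measures, it follows that the mass of $B(x,r)$ is comparable to the mass of $Q_j(x)$ when $b^{-j-1}<r\leq b^{-j}$, and to the volume of $B(x,r)$ when $r\geq1$. So all three are doubling with full support, and (2) holds. Property (1) follows from \eqref{e:lower}.

\item {\it The measure $\mu$ is $m$-rectifiable.} By \eqref{e:lower}, $\nu$ has positive lower $1$-density almost everywhere. By Corollary \ref{c:conn}(1), it is carried by countably many $1$-images $\Gamma_i$. So $\mu$ is carried by the $m$-images $[-k,k]^{m-1}\times\Gamma_i$.

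\item {\it The measure $\mu'$ vanishes on $m$-images.} Fix a unit cube $Q_0$. If $\dist(x,\partial Q_j(x))<b^{-j-t}$ for an integer $t\geq0$, then $Q_{j+1}(x),\dots,Q_{j+t}(x)$ are all boundary children. The set of such $x\in Q_0$ has $\mu'$-mass at most $(b^d\delta')^t\leq b^{-2t/\eta}$. For $t=\lceil\eta\log_b(j+1)\rceil$, this is at most $(j+1)^{-2}$. Put $\rho_j=b^{-j}(j+1)^{-\eta}$. By the Borel--Cantelli lemma, $\mu'$-almost all of $Q_0$ is covered by the sets
\[
K_k=\{x\in Q_0:\dist(x,\partial Q_j(x))\geq\rho_j/k\mbox{ for all }j\geq0\},\qquad k\geq1.
\]

For distinct $x,y\in Q_0$, let $\varrho(x,y)=\rho_j$, where $j$ is the first index with $Q_j(x)\neq Q_j(y)$. This is a separable ultrametric with the usual Borel sets, and $\varrho(x,y)\leq k|x-y|$ on $K_k$. For $\rho_{j+1}<r\leq\rho_j$, the $\varrho$-ball with center $x$ and radius $r$ is $Q_j(x)$. By \eqref{e:upper}, this cube has $\mu'$-mass at most $b^{1-jm}g_j$. So, computed in the metric $\varrho$,
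\[
I_m(\mu',x)\geq\sum_j\frac{\rho_j-\rho_{j+1}}{(b^{1-jm}g_j)^{1/m}}\geq\frac1{2b}\sum_j(j+1)^{-\eta-s/m}=\infty
\]
for every $x\in Q_0$. By Theorem \ref{t:dini}(2), $\mu'$ vanishes on every $m$-image in $(Q_0,\varrho)$. If $\Gamma$ is an $m$-image in $\bR^d$, then $\Gamma\cap K_k$ is an $m$-image in $(Q_0,\varrho)$. Hence $\mu'(\Gamma\cap Q_0)=0$. As $Q_0$ was arbitrary, (3) follows.\qedhere
\end{enumerate}
\end{proof}

\section{Appendix: Proof of Lemma \ref{l:tree}}

Suppose first that $K=f(A)$, where $A\subseteq[0,L]$ and $f$ is $1$-Lipschitz. Condition (i) is clear. Consecutive $r$-components of $A$ are separated by a gap of $\overline A$ of length at least $r$. So $n(K,r)\leq n(A,r)\leq1+\#\{I:|I|\geq r\}$, where $I$ ranges over these gaps. Therefore $\sum_r r\,n(K,r)\leq2+2\sum_I|I|\leq2+2L$.

Conversely, assume (i) and (ii). Then $K$ is bounded. The function $n(K,t)$ is nonincreasing in $t$ and equals $1$ for $t>\diam K$. Hence
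\[
L:=4C+\int_0^\infty(n(K,t)-1)\,dt<\infty.
\]
Let $F\subseteq K$ be finite, and take $\delta\in(0,1]$ with $\#F\leq C/\delta$. Let $G$ be the union of $F$ and a maximal $\delta$-separated subset of $K$, so that $\#G\leq2C/\delta$. Every point of $K$ is at distance less than $\delta$ from $G$, which gives $n(G,t+2\delta)\leq n(K,t)$ for all $t>0$.

Build a spanning tree on $G$ by going through the pairs of points in order of increasing distance, adding an edge whenever it creates no cycle. For each $t>0$, this tree has exactly $n(G,t)-1$ edges of length at least $t$. Its length is thus
\[
\int_0^\infty(n(G,t)-1)\,dt\leq2\delta\,\#G+\int_0^\infty(n(K,t)-1)\,dt\leq L.
\]
Walk around the tree at unit speed, using each edge twice, and record the time of the first visit to each vertex. This gives a map $g:F\to[0,2L]$ with $|g(x)-g(y)|\geq|x-y|$ for all $x,y\in F$.

Each of these inequalities defines a closed subset of the compact space $[0,2L]^K$, and we have just shown that any finitely many of them can be satisfied together. So some map $g:K\to[0,2L]$ satisfies all of them. Its inverse is a $1$-Lipschitz map from $g(K)$ onto $K$. \qed

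\end{document}
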